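\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bD}{\mathbb{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\ca}{c_{\mathrm{area}}}
\newcommand{\Cliff}{\operatorname{Cliff}}
\newcommand{\sys}{\operatorname{sys}}

\begin{document}

\title[The surfaces with the most cylinders]{Clifford indices and Siegel-Veech constants:\\ the translation surfaces with the most cylinders}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the largest area Siegel-Veech constant of a translation surface of genus $g$. It is $(g+1)(2g+1)/(2\pi^2g)$, and it is attained exactly on the hyperelliptic component of $\cH(g-1,g-1)$.

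We prove that a surface whose constant exceeds $3(g+3)/(4\pi^2)$, which is about three quarters of the maximum, has an involution preserving its flat structure with quotient of genus less than $(g-1)/6$. Ward's lattice surfaces show that this threshold is sharp up to an additive constant, and they attain the corresponding bound in the minimal stratum exactly.

The main tool bounds the sum of the Lyapunov exponents of an arbitrary $SL(2,\bR)$--orbit closure by an integral of Clifford indices, computed on any one of its surfaces.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{S:intro}

A \emph{translation surface} is a pair $(X,\omega)$ consisting of a compact Riemann surface and a nonzero holomorphic one form. Its regular closed geodesics come in parallel families, which fill out cylinders, and the number of cylinders of circumference at most $R$ grows quadratically in $R$ \cite{Ma1,Ma2}. The rate of growth is measured by a Siegel-Veech constant, which depends on the $SL(2,\bR)$--orbit closure of the surface. Orbit closures have not been classified, so their Siegel-Veech constants cannot be listed. Nonetheless one may ask how large these constants can be in a given genus, and which surfaces make them large. We answer both questions for the count in which cylinders are weighted by area.

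\textbf{The area Siegel-Veech constant.} Throughout, surfaces have genus $g\geq 2$ and area one. We write $\cH(m_1,\dots,m_n)$ for the stratum of such surfaces with zeros of orders $m_j\geq 1$. Let $N(X,\omega,R)$ be the sum of the areas of the maximal cylinders of circumference at most $R$. For each ergodic $SL(2,\bR)$--invariant probability measure $\nu$ on a stratum there is a constant $\ca(\nu)$ such that
$$N(X,\omega,R)\sim \ca(\nu)\cdot \pi R^2$$
for $\nu$--almost every surface \cite{V,EMa}. Our normalization is that of \cite{EKZ}, in which a torus has constant $3/\pi^2$.

The orbit closure of any $(X,\omega)$ is the support of a canonical ergodic measure $\nu_{X,\omega}$, and every ergodic measure arises in this way \cite{EMi,EMM}. We set $\ca(X,\omega)=\ca(\nu_{X,\omega})$.

\begin{thm}\label{T:max}
Every translation surface of genus $g$ satisfies
$$\ca(X,\omega)\leq \frac{(g+1)(2g+1)}{2\pi^2 g}.$$
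Equality holds if and only if $(X,\omega)$ lies in $\cH^{hyp}(g-1,g-1)$.
\end{thm}

Here $\cH^{hyp}(g-1,g-1)$ is the component consisting of hyperelliptic surfaces whose two zeros are exchanged by the hyperelliptic involution \cite{KZ}.

\textbf{Double covers.} Call $(X,\omega)$ a \emph{special double cover} if $X$ has a holomorphic involution $\sigma$ such that $\sigma^*\omega=\pm\omega$ and $X/\sigma$ has genus less than $(g-1)/6$. Hyperelliptic surfaces are examples. It turns out that there is no other way to come close to the maximum.

\begin{thm}\label{T:double}
If $\ca(X,\omega)>\dfrac{3(g+3)}{4\pi^2}$, then $(X,\omega)$ is a special double cover.
\end{thm}

The bound in Theorem \ref{T:max} is asymptotic to $g/\pi^2$, and the threshold in Theorem \ref{T:double} is asymptotic to three quarters of this. So a count of long closed geodesics, if it comes out large enough, forces the surface to have a symmetry.

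\textbf{Ward's surfaces.} Ward found a family of lattice surfaces by unfolding billiards in the triangles with angles $\frac{\pi}{2m},\frac{\pi}{m},\frac{(2m-3)\pi}{2m}$ \cite{Wa}. They generate the Teichm\"uller curves $\T(3,m)$ of \cite{BM,Wr}. These surfaces are extremal once special double covers are set aside.

\begin{thm}\label{T:ward}
Let $g\geq 3$. If $(X,\omega)\in\cH(2g-2)$ is not a special double cover, then
$$\ca(X,\omega)\leq \frac{3g(g+1)}{2\pi^2(2g-1)}.$$
If $g\not\equiv 2 \pmod 3$, then the surfaces generating $\T(3,g+1)$ lie in $\cH(2g-2)$, are not special double covers, and attain this bound.
\end{thm}

In particular, for these $g$ the threshold in Theorem \ref{T:double} cannot be lowered by $9/(8\pi^2)$. The three bounds are compared in Table \ref{Tab}.

\begin{table}[h]
\renewcommand{\arraystretch}{1.4}
\begin{tabular}{|l|c|c|c|c|c|}
\hline
genus & $3$ & $4$ & $6$ & $7$ & $10$\\ \hline
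maximum & $\frac{14}3$ & $\frac{45}8$ & $\frac{91}{12}$ & $\frac{60}7$ & $\frac{231}{20}$\\ \hline
threshold & $\frac92$ & $\frac{21}4$ & $\frac{27}4$ & $\frac{15}2$ & $\frac{39}4$\\ \hline
Ward & $\frac{18}5$ & $\frac{30}7$ & $\frac{63}{11}$ & $\frac{84}{13}$ & $\frac{165}{19}$\\ \hline
\end{tabular}
\medskip
\caption{The values of $\pi^2\ca$ in Theorems \ref{T:max}, \ref{T:double} and \ref{T:ward}.}\label{Tab}
\end{table}

\textbf{Lyapunov exponents.} Let $1=\lambda_1\geq\dots\geq\lambda_g\geq 0$ be the nonnegative Lyapunov exponents of the Hodge bundle with respect to $\nu$, and let $\Lambda(\nu)$ be their sum. The theorems above all come from one estimate for $\Lambda(\nu)$. If $\omega$ has divisor $\sum m_jp_j$, define
$$D(s)=\sum_{j=1}^n \lfloor s(m_j+1)\rfloor\, p_j \qquad (0\leq s<1).$$
These divisors increase from $0$ to the divisor of $\omega$. For an effective divisor $D$, put $\Cliff(D)=\deg D-2(h^0(D)-1)$.

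\begin{thm}\label{T:cliff}
Let $\nu$ be an ergodic $SL(2,\bR)$--invariant probability measure on a stratum, and let $(X,\omega)$ be any surface in its support. Then
$$\Lambda(\nu)\leq \int_0^1 h^0(D(s))\,ds=\frac{g+1}{2}-\int_0^{1/2}\Cliff(D(s))\,ds.$$
\end{thm}

\begin{cor}\label{C:lyap}
Every orbit closure in genus $g$ has $\Lambda\leq (g+1)/2$. If $(X,\omega)$ has $n$ zeros and is not a special double cover, then its orbit closure has
$$\Lambda<\frac{5g}{12}+\frac{n}{24}+1.$$
\end{cor}

\textbf{Notes and references.} The closest earlier work is that of Yu and Zuo \cite{YZ1,YZ2}, which followed the results of Chen and M\"oller in low genus \cite{CM}. Yu and Zuo filter the Hodge bundle of a \emph{Teichm\"uller curve} by order of vanishing at the zeros, bound the degrees of the graded pieces, and use Clifford's theorem to obtain $\Lambda\leq (g+1)/2$. For Teichm\"uller curves, Theorem \ref{T:cliff} is a reformulation of their estimate, and the idea of applying Clifford's theorem to it is theirs. By continuity of Lyapunov exponents \cite{BEW}, their inequality $\Lambda\leq(g+1)/2$ passes to orbit closures in which Teichm\"uller curves equidistribute. A non-arithmetic orbit closure need not be of this kind. We replace degrees of line bundles by a subharmonicity argument on Teichm\"uller disks, which applies to every invariant measure.

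For arbitrary orbit closures, Dozier showed that Siegel-Veech constants are bounded on each stratum \cite{D}. The formula of Eskin, Kontsevich and Zorich \cite{EKZ}, together with the trivial bound $\Lambda\leq g$, gives an explicit bound for $\ca$, which is asymptotic to $5g/(2\pi^2)$. The value of $\ca$ on the hyperelliptic components is also computed in \cite{EKZ}.

To our knowledge, Theorems \ref{T:double} and \ref{T:ward} are new even for Teichm\"uller curves. The strengthening of Clifford's theorem used in their proofs is classical; compare \cite[Section 5]{Be}. That Weierstrass points of large weight force a curve to be a double cover is also a known phenomenon; see \cite{T}. The Lyapunov exponents of $\T(3,m)$ are taken from \cite{BM,Wr}.

Two questions are not settled here. We do not know the exact additive constant in Theorem \ref{T:double}. Also, our method depends on the weighting by area, and gives no upper bound for the unweighted counts of cylinders or saddle connections.

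\section{Key ideas for the upper bounds}\label{S:ideas}

In this section we state the results that we quote, and explain where the divisors $D(s)$ come from. We fix a stratum $\cH=\cH(m_1,\dots,m_n)$ and an ergodic invariant probability measure $\nu$ on it, and set
$$x_j=\frac{1}{m_j+1}.$$

\subsection{From cylinders to exponents.} The following is \cite[Theorem 1]{EKZ}. It is proved there under a regularity hypothesis on $\nu$, which always holds by \cite{AMY}.

\begin{thm}\label{T:EKZ}
We have $\Lambda(\nu)=\kappa+\frac{\pi^2}{3}\ca(\nu)$, where
$$\kappa=\frac1{12}\sum_j\frac{m_j(m_j+2)}{m_j+1}=\frac1{12}\Big(2g-2+\sum_j(1-x_j)\Big).$$
\end{thm}

We also use the fact that $\Lambda(\nu)=(g+1)/2$ for every $\nu$ supported in $\cH^{hyp}(g-1,g-1)$ \cite[Corollary 1]{EKZ}.

\subsection{From exponents to curvature.} For $\tau$ in the unit disk $\bD$, let $A_\tau\in SL(2,\bR)$ be the linear map
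$$\zeta\mapsto \frac{\zeta+\tau\bar\zeta}{\sqrt{1-|\tau|^2}}$$
of $\bC$. Every element of $SL(2,\bR)$ is some $A_\tau$ followed by a rotation. The \emph{Teichm\"uller disk} of $(X,\omega)$ is the holomorphic family $(X_\tau,\omega_\tau)$, where $X_\tau$ is the complex structure in which $\omega_\tau=\omega+\tau\bar\omega$ is holomorphic. The form $\omega_\tau$ has area $1-|\tau|^2$, and
$$A_\tau(X,\omega)=\big(X_\tau,\ \omega_\tau/\sqrt{1-|\tau|^2}\big).$$

We give holomorphic one forms the inner product $\frac i2\int\alpha\wedge\bar\beta$, and we write
$$\Delta=(1-|\tau|^2)^2\,\partial_\tau\partial_{\bar\tau}.$$
Thus $\Delta\log(1-|\tau|^2)=-1$. The next result is due to Kontsevich and Forni \cite{K,F}; see also \cite[Section 3]{EKZ}.

\begin{thm}\label{T:KF}
There is a continuous rotation invariant function $\Phi:\cH\to[0,g]$ with the following properties. If $H(\tau)$ is the Gram determinant of a local holomorphic frame of the Hodge bundle over the Teichm\"uller disk of $(X,\omega)$, then
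$$-\Delta\log H(\tau)=\Phi(A_\tau(X,\omega)).$$
Moreover $\Lambda(\nu)=\int\Phi\,d\nu$.
\end{thm}

Finally, let $\sys(X,\omega)$ be the length of a shortest saddle connection. By \cite{V,EMa} we have $\nu(\sys<\varepsilon)=O(\varepsilon^2)$, and hence
\begin{equation}\label{E:sys}
\int\log^+(1/\sys)\,d\nu<\infty.
\end{equation}

\subsection{Taylor coefficients at the zeros.} Near $p_j$ there is a coordinate $z$, unique up to a root of unity, in which $\omega=d(z^{m_j+1})$. Expand a holomorphic one form as
$$\alpha=\sum_{k\geq 1}c_{j,k}(\alpha)\,z^{k-1}dz.$$
Multiplying $\omega$ by $t>0$ multiplies $c_{j,k}$ by $t^{-kx_j}$. We therefore call $kx_j$ the \emph{weight} of the pair $(j,k)$.

The $2g-2$ functionals $c_{j,k}$ with $1\leq k\leq m_j$ have common kernel $\bC\omega$. Any $g-1$ of them that are linearly independent give a nonzero determinant on $H^0(X,K)/\bC\omega$, where $K$ is the canonical class. Along a Teichm\"uller disk this determinant is a holomorphic function times an explicit factor. The logarithm of a holomorphic function is subharmonic, and this bounds the average of $\Phi$ by one plus the sum of the weights that were used.

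To get the best bound one should use the smallest weights possible. The functionals of weight at most $s$ vanish on $\alpha$ exactly when $\alpha$ vanishes on $D(s)$, so the best choice is governed by the linear series $|D(s)|$. After that, the problem is one about special divisors on a single curve.

\section{The Clifford integral bounds the Lyapunov sum}\label{S:cliff}

In this section we prove Theorem \ref{T:cliff}.

\subsection{A sum of determinants.} Let $J$ be the set of pairs $(j,k)$ with $1\leq k\leq m_j$. For a subset $I\subset J$ of size $g-1$, put
$$W(I)=\sum_{(j,k)\in I}kx_j \qquad\text{and}\qquad \delta_I(X,\omega)=\big|\det\big(c_{j,k}(\alpha_l)\big)\big|.$$
Here $(j,k)$ runs over $I$, and $\alpha_1,\dots,\alpha_{g-1}$ is an orthonormal basis of the orthogonal complement of $\omega$ in $H^0(X,K)$. The number $\delta_I$ depends neither on this basis nor on the choice of roots of unity. For $w\in\bR$ define
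$$G_w=\sum_{W(I)=w}\delta_I^2.$$
This sum does not depend on how zeros of equal order are labeled, so $G_w$ is a continuous function on $\cH$. It is invariant under rotation, since rotating $\omega$ multiplies each $c_{j,k}$ by a number of absolute value one.

\begin{lem}\label{L:size}
There is a constant $C$ such that $G_w\leq C\max(1,1/\sys)^{2g-2}$ on $\cH$.
\end{lem}

\begin{proof}
The flat ball of radius $\sys/2$ about $p_j$ is an embedded cone. In the coordinate $z$ it is the disk $|z|<\rho$, where $\rho=(\sys/2)^{x_j}$. If $\alpha$ has norm one, integration over this disk gives
$$|c_{j,k}(\alpha)|^2\,\pi\rho^{2k}/k\leq 1.$$
For $k\leq m_j$ we have $\rho^k\geq\min(1,\sys/2)$. So each entry of each determinant is at most a constant times $\max(1,1/\sys)$.
\end{proof}

\begin{lem}\label{L:disk}
Fix $(X,\omega)$ and put $G(\tau)=G_w(A_\tau(X,\omega))$. Then $G$ is smooth, and either it vanishes identically or its zeros are isolated. Where $G>0$,
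$$\Delta\log G(\tau)\geq \Phi(A_\tau(X,\omega))-1-w.$$
\end{lem}

\begin{proof}
Work locally in $\tau$. Choose a holomorphic frame $\omega_\tau,\theta_1,\dots,\theta_{g-1}$ of the Hodge bundle, with Gram determinant $H(\tau)$. The Gram determinant of the projections of the $\theta_l$ to the orthogonal complement of $\omega_\tau$ is then $H(\tau)/(1-|\tau|^2)$.

The zeros of $\omega_\tau$, and the coordinates $z$ in which $\omega_\tau=d(z^{m_j+1})$, vary holomorphically with $\tau$. Let $h_I(\tau)$ be the determinant of the coefficients of $\theta_1,\dots,\theta_{g-1}$ indexed by $I$, taken in these coordinates. It is holomorphic. Passing from $\omega_\tau$ to the area one form $\omega_\tau/\sqrt{1-|\tau|^2}$ multiplies $c_{j,k}$ by $(1-|\tau|^2)^{kx_j/2}$. Hence
$$G(\tau)=\frac{(1-|\tau|^2)^{1+w}}{H(\tau)}\sum_{W(I)=w}|h_I(\tau)|^2 .$$
This proves the first assertions. The logarithm of the sum is subharmonic, so the inequality follows from Theorem \ref{T:KF}.
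\end{proof}

\subsection{Averaging.}

\begin{prop}\label{P:average}
If $G_w$ is nonzero at some point of the support of $\nu$, then $\Lambda(\nu)\leq 1+w$.
\end{prop}

\begin{proof}
We first check that $G_w>0$ almost everywhere. The surfaces on whose entire orbit $G_w$ vanishes form a closed invariant set. Its complement is open and meets the support of $\nu$, so by ergodicity this set has measure zero. For any other surface, Lemma \ref{L:disk} gives $G_w(A_\tau(X,\omega))>0$ for almost every $\tau$. Since each $A_\tau$ preserves $\nu$, Fubini's theorem shows that $\nu(G_w=0)=0$.

For $\varepsilon>0$ set
$$u=\log(G_w+\varepsilon)\qquad\text{and}\qquad \Psi=\frac{G_w}{G_w+\varepsilon}\,(\Phi-1-w).$$
The function $\Psi$ is bounded, and $u$ is integrable by Lemma \ref{L:size} and \eqref{E:sys}. On each Teichm\"uller disk $u$ is smooth, and we claim that $\Delta u\geq\Psi$. Where $G_w>0$, this follows from Lemma \ref{L:disk}, because $t\mapsto\log(e^t+\varepsilon)$ is convex with derivative $e^t/(e^t+\varepsilon)$. Where $G_w=0$, the function $u$ has a minimum and $\Psi=0$.

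Green's formula on the disk $|\tau|<\frac12$ now gives, for every $(X,\omega)$,
$$\frac1{2\pi}\int_0^{2\pi}u\big(A_{e^{i\theta}/2}(X,\omega)\big)\,d\theta-u(X,\omega)\geq\int_{|\tau|<1/2}\Psi(A_\tau(X,\omega))\,\phi(\tau)\,dA,$$
where $dA$ is Euclidean area and
$$\phi(\tau)=\frac{2}{\pi}\cdot\frac{-\log|2\tau|}{(1-|\tau|^2)^2}$$
is positive and integrable. Integrate this inequality with respect to $\nu$. By invariance the left side integrates to zero, and the right side integrates to a positive multiple of $\int\Psi\,d\nu$. Hence $\int\Psi\,d\nu\leq0$. Letting $\varepsilon\to0$ gives $\int\Phi\,d\nu\leq 1+w$, and Theorem \ref{T:KF} completes the proof.
\end{proof}

\subsection{The best choice of coefficients.}

\begin{proof}[\textbf{\emph{Proof of Theorem \ref{T:cliff}}}]
List the functionals $c_{j,k}$ on $H^0(X,K)$, for $(j,k)\in J$, in order of increasing weight. Keep each one that is independent of its predecessors. The common kernel of all of them is $\bC\omega$, so we keep a set $I$ of size $g-1$, and $\delta_I(X,\omega)\neq0$.

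The functionals of weight at most $s$ have common kernel $H^0(X,K-D(s))$. Therefore exactly $h^0(K-D(s))-1$ members of $I$ have weight greater than $s$. By Proposition \ref{P:average},
\begin{equation}\label{E:KD}
\Lambda(\nu)\leq 1+W(I)=\int_0^1h^0(K-D(s))\,ds.
\end{equation}

For all but finitely many $s$, the divisor $D(s)+D(1-s)$ is the divisor of $\omega$. So the last integral equals $\int_0^1h^0(D(s))\,ds$. For the same values of $s$, Riemann-Roch gives
$$h^0(D(s))+h^0(D(1-s))=2h^0(D(s))+g-1-\deg D(s).$$
The right side is $g+1-\Cliff(D(s))$. Integrating over $0<s<\frac12$ gives the second expression in the theorem.
\end{proof}

\section{The largest Siegel-Veech constant}\label{S:max}

From now on we write
$$d(s)=\deg D(s)\qquad\text{and}\qquad P=\int_0^{1/2}\Cliff(D(s))\,ds.$$
Theorems \ref{T:cliff} and \ref{T:EKZ} give
\begin{equation}\label{E:main}
\frac{\pi^2}3\ca(\nu)\leq\frac{g+1}2-P-\kappa,
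\end{equation}
where $P$ may be computed on any surface in the support of $\nu$.

\subsection{Clifford's theorem.} If $s<\frac12$, then $\lfloor s(m_j+1)\rfloor\leq m_j/2$, with strict inequality when $m_j$ is odd. So $d(s)\leq g-1$, and $D(s)$ is special. Clifford's theorem \cite[Chapter III]{ACGH} gives $\Cliff(D(s))\geq0$. Since $\Cliff(D(s))$ has the parity of $d(s)$,
\begin{equation}\label{E:odd}
P\geq\text{the length of }\{s\in(0,\tfrac12): d(s)\text{ is odd}\}.
\end{equation}
In particular $P\geq 0$, which proves the first statement of Corollary \ref{C:lyap}.

\subsection{Comparing strata.}

\begin{proof}[\textbf{\emph{Proof of Theorem \ref{T:max}}}]
Compute $P$ on $(X,\omega)$ itself, and put
$$Q=12P+\sum_j(1-x_j).$$
Then \eqref{E:main} reads
$$\frac{\pi^2}3\ca(X,\omega)\leq\frac g3+\frac23-\frac Q{12}.$$
The bound in the theorem corresponds to the value $Q=2-2/g$, so we must show that $Q\geq 2-2/g$.

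Order the zeros so that $x_1\leq\dots\leq x_n\leq\frac12$. Since $\sum 1/x_j=2g-2+n$, we have $x_1\leq n/(2g-2+n)$. We will use that, for any $y\geq x_1$, the integer $\lfloor s/x_1\rfloor$ is odd on at least half of the interval $(x_1,y)$.

\emph{Case 1: $n\geq 4$.} Here $Q\geq 2$.

\emph{Case 2: $n=3$.} Here $Q\geq 2-x_1\geq 2-\frac3{2g+1}>2-\frac2g$.

\emph{Case 3: $n=1$.} Here $d(s)=\lfloor s/x_1\rfloor$, so \eqref{E:odd} gives $P\geq\frac12(\frac12-x_1)$. Thus $Q\geq 4-\frac7{2g-1}$, which is greater than $2-\frac2g$ for all $g\geq2$.

\emph{Case 4: $n=2$.} For $s<x_2$ we have $d(s)=\lfloor s/x_1\rfloor$, so \eqref{E:odd} gives $P\geq\frac12(x_2-x_1)$. Thus
$$Q\geq 2-2x_1+5(x_2-x_1)\geq 2-\frac2g.$$

This proves the inequality. It also shows that equality requires $m_1=m_2=g-1$ and $P=0$. If $g=2$, the surface then lies in $\cH(1,1)=\cH^{hyp}(1,1)$. If $g\geq3$, then $D(s)=p_1+p_2$ on the nonempty interval $\frac1g<s<\min(\frac2g,\frac12)$. So $P=0$ forces $h^0(p_1+p_2)=2$. This says that $X$ is hyperelliptic and that the involution exchanges $p_1$ and $p_2$.

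Conversely, on $\cH^{hyp}(g-1,g-1)$ we have $\Lambda=(g+1)/2$ and $\kappa=\frac1{12}(2g-\frac2g)$, so equality holds by Theorem \ref{T:EKZ}.
\end{proof}

\section{Special double covers}\label{S:double}

In this section we prove Theorem \ref{T:double}. Call a holomorphic involution of $X$ \emph{small} if its quotient has genus less than $(g-1)/6$. No compatibility with $\omega$ is required in this definition.

\subsection{Involutions along a Teichm\"uller disk.}

\begin{lem}\label{L:inv}
If $(X,\omega)$ is not a special double cover, then some $X_\tau$ has no small involution.
\end{lem}

\begin{proof}
Suppose that every $X_\tau$ has a small involution, and lift the disk to Teichm\"uller space. Each point of the disk is fixed by a mapping class of order two whose quotient has genus less than $(g-1)/6$. There are countably many such classes. The fixed set of each one is an analytic subset of $\bD$, so it is either discrete or all of $\bD$. Hence one class fixes the whole disk.

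This class is represented by a small involution $\sigma$ of $X$, and also by an involution of $X_{1/2}$. Composing the Teichm\"uller map $X\to X_{1/2}$ on both sides with these involutions gives a homotopic Teichm\"uller map, whose initial quadratic differential is $\sigma^*\omega^2$. By Teichm\"uller's uniqueness theorem, $\sigma^*\omega^2$ is a positive multiple of $\omega^2$. Since $\sigma$ has order two, $\sigma^*\omega=\pm\omega$.
\end{proof}

\subsection{Improving on Clifford's theorem.} The next lemma is classical. We include the proof in order to keep track of the genus of the quotient and of the exceptional case.

\begin{lem}\label{L:cast}
Suppose $X$ has no small involution. Let $D$ be an effective divisor of degree $d\leq g-1$, and put $r=h^0(D)-1$. Then either $d\geq3r$, or $r\geq2$ and $d=g-1=3r-1$.
\end{lem}

\begin{proof}
We may assume $r\geq1$. It suffices to treat the moving part of $D$, so we may also assume that $|D|$ has no base points. Let $Y$ be the normalization of the image of $X$ in $\mathbb{P}^r$, let $h$ be its genus, and let $e$ be the degree of $X\to Y$. Then $D$ is the pullback of a divisor $D'$ on $Y$ of degree $d'=d/e$, with $h^0(D')=r+1$. In particular $d'\geq r$. If $e\geq3$ we are done.

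Suppose $e=2$. If $D'$ is special, Clifford's theorem gives $d=2d'\geq4r$. Otherwise $r=d'-h$. In that case $d<3r$ would imply $h<d'/3\leq(g-1)/6$, so that $X$ would have a small involution.

Suppose $e=1$. Then $r\geq2$. As $D$ is special, $d\geq2r$. Castelnuovo's lemma for birational linear series \cite[Chapter III, Section 2]{ACGH} gives
$$h^0(2D)\geq h^0(D)+\min(d,2r-1)=3r.$$
If $2D$ is nonspecial, then $h^0(2D)=2d-g+1\leq d$. If $2D$ is special and not canonical, then $h^0(2D)\leq d$ by the equality case of Clifford's theorem, since $X$ is not hyperelliptic. If $2D$ is canonical, then $d=g-1$ and $h^0(2D)=d+1$. The lemma follows in each case.
\end{proof}

\subsection{The threshold.}

\begin{proof}[\textbf{\emph{Proof of Theorem \ref{T:double} and Corollary \ref{C:lyap}}}]
Suppose that $(X,\omega)$ is not a special double cover. By Lemma \ref{L:inv} we may move along its orbit and assume that $X$ has no small involution. This does not change the measure $\nu_{X,\omega}$.

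For $s<\frac12$, Lemma \ref{L:cast} gives $\Cliff(D(s))\geq d(s)/3$, except that $\Cliff(D(s))=(d(s)-2)/3$ is possible when $d(s)=g-1$ and $g\geq6$. The equality $d(s)=g-1$ can hold for some $s<\frac12$ only if every $m_j$ is even. It then holds on an interval of length $1/(2(M+1))$, where $M=\max m_j$. Hence
\begin{equation}\label{E:P}
P\geq\frac13\int_0^{1/2}d(s)\,ds-\eta,
\end{equation}
where $\eta=1/(3(M+1))$ if $g\geq 6$ and every $m_j$ is even, and $\eta=0$ otherwise.

A direct computation gives
$$\int_0^{1/2}\lfloor s(m_j+1)\rfloor\,ds=
\begin{cases}(m_j-1)/8&\text{if $m_j$ is odd,}\\ (m_j-1+x_j)/8&\text{if $m_j$ is even.}\end{cases}$$
Since $\eta\leq\frac19$, it follows that $P\geq(2g-2-n)/24-\frac19$. By Theorem \ref{T:cliff},
$$\Lambda\leq\frac{5g}{12}+\frac n{24}+\frac7{12}+\frac19,$$
which proves the second statement of Corollary \ref{C:lyap}.

Now write $\kappa=\frac1{12}\sum(m_j+1-x_j)$, and substitute \eqref{E:P} into \eqref{E:main}. Using $\sum m_j=2g-2$, we obtain
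$$\frac{\pi^2}3\ca(X,\omega)\leq\frac{g+3}4-\frac1{24}\sum_{m_j\text{ odd}}(1-2x_j)-\frac1{24}\sum_{m_j\text{ even}}(1-x_j)+\eta.$$
Both sums are nonnegative. If $\eta\neq0$, then every $m_j$ is even and $g\geq6$, so
$$\frac1{24}\sum_j(1-x_j)=\frac1{24}\sum_j\frac{m_j}{m_j+1}\geq\frac{2g-2}{24(M+1)}>\eta.$$
In all cases $\frac{\pi^2}3\ca(X,\omega)\leq\frac{g+3}4$, as required.
\end{proof}

\section{Comparison to Ward's surfaces}\label{S:ward}

In this section we prove Theorem \ref{T:ward}. In $\cH(2g-2)$ we have
$$\kappa=\frac{g(g-1)}{3(2g-1)}.$$
So by Theorem \ref{T:EKZ}, the inequality to be proved is equivalent to
\begin{equation}\label{E:ward}
(2g-1)\Lambda\leq\frac{g(5g+1)}6.
\end{equation}

\subsection{Weierstrass gaps.} Let $p$ be the zero of $\omega$. Recall that an integer $i\geq0$ is a \emph{nongap} at $p$ if some function on $X$ has polar divisor $ip$, and is a \emph{gap} otherwise. The nongaps form a semigroup. Because $(2g-2)p$ is canonical, for $0\leq i\leq 2g-1$ exactly one of $i$ and $2g-1-i$ is a gap. In particular $2g-1$ is a gap.

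\begin{prop}\label{P:gaps}
If $g\geq 3$ and $X$ has no small involution, then the sum of the gaps at $p$ is at most $g(5g+1)/6$.
\end{prop}

\begin{proof}
Let $n_1<\dots<n_t$ be the positive nongaps that are at most $g-1$. Pairing $i$ with $2g-1-i$ shows that the sum of the gaps is
$$2g-1+\frac{g(g-1)}2+S,\qquad\text{where}\quad S=\sum_{j=1}^t(2g-1-2n_j).$$
So we must show that $S\leq(g-1)(g-3)/3$. We may assume $t\geq1$.

We have $h^0(n_jp)=j+1$. By Lemma \ref{L:cast}, $n_j\geq3j$ for all $j$, with the possible exception that $t\geq2$ and $n_t=g-1=3t-1$. Put $b=\lfloor(g-1)/3\rfloor$ and
$$T=\sum_{j=1}^b(2g-1-6j)=b(2g-4-3b).$$
Every term of this sum is positive. The sum equals $(g-1)(g-3)/3$ if $g\not\equiv2\pmod3$, and is larger than that by $\frac13$ if $g\equiv2\pmod3$.

If $g\not\equiv2\pmod 3$ and the exception does not occur, then $S\leq T$ and we are done.

If $g\equiv2\pmod3$, the exception cannot occur. The gap $2g-1$ is a multiple of $3$, so $3$ is a gap. Hence $n_1\geq4$ and $S\leq T-2$.

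If the exception occurs, then $g=3t$ and $b=t-1$. Were $3$ a nongap, $2g-1=n_t+3t$ would be a nongap too. So again $n_1\geq4$. The last term of $S$ equals $1$, and therefore $S\leq T-2+1$.
\end{proof}

\subsection{The extremal surfaces.} We need the following facts about $\T(3,m)$, for $m\geq4$ not divisible by $3$. They are in \cite{BM} and in \cite[Sections 1, 3 and 6]{Wr}.

\begin{thm}\label{T:BM}
The Teichm\"uller curve $\T(3,m)$ has genus $g=m-1$ fibers, and is generated by a form with a single zero on the curve
$$y^{2m}=(u-2)(u+1)^2.$$
Its $g$ nonnegative Lyapunov exponents are the positive numbers of the form
$$\frac{1-\frac km-\frac l3}{1-\frac1m-\frac13}=\frac{3m-3k-lm}{2m-3},$$
with $k$ and $l$ positive integers.
\end{thm}

\begin{proof}[\textbf{\emph{Proof of Theorem \ref{T:ward}}}]
Suppose $(X,\omega)\in\cH(2g-2)$ is not a special double cover. By Lemma \ref{L:inv} we may assume that $X$ has no small involution. The number of gaps greater than $i$ is $h^0(K-ip)$, so \eqref{E:KD} gives
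$$(2g-1)\Lambda\leq\sum_{i=0}^{2g-2}h^0(K-ip)=\text{the sum of the gaps at }p.$$
Now \eqref{E:ward} follows from Proposition \ref{P:gaps}.

Next let $g\not\equiv2\pmod3$, and put $m=g+1$, so that $2m-3=2g-1$. For a positive integer $a$ prime to $3$, the positive numbers $a-3k$ with $k\geq1$ have sum $(a-1)(a-2)/6$. Taking $l=1$ and $l=2$ in Theorem \ref{T:BM}, we find that on $\T(3,m)$,
$$(2g-1)\Lambda=\frac{(2m-1)(2m-2)+(m-1)(m-2)}6=\frac{g(5g+1)}6.$$
So equality holds in \eqref{E:ward}.

It remains to check that these surfaces are not special double covers. An involution with $\sigma^*\omega=\pm\omega$ remains holomorphic along the whole orbit, so it suffices to consider the curve in Theorem \ref{T:BM}. On this curve $y$ is a function of degree three. If the curve is also a double cover of a curve of genus $h$, the Castelnuovo-Severi inequality gives $g\leq2h+2$. Since $g\geq3$, this implies $h\geq(g-1)/6$.
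\end{proof}

Finally,
$$\frac{g(g+1)}{2(2g-1)}=\frac{g+3}4-\frac38+\frac3{8(2g-1)}.$$
So the Siegel-Veech constant of Ward's surfaces is within $9/(8\pi^2)$ of the threshold in Theorem \ref{T:double}, as stated in the introduction.

\end{document}
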